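\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\rr}{{\mathbf r}}
\newcommand{\vol}{{\mathsf v}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[Harmonic measure equal to Hausdorff measure]{Compact sets whose harmonic measure equals Hausdorff measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge2$ we determine the exponents $s$ for which the harmonic measure with pole at infinity of a compact set $K\subset\R^n$ can be exactly equal to $\HH^s|_K$. For subsets of a hyperplane the range is $n-2<s\le n-3/2$, and for arbitrary compact sets it is $n-2<s\le n-1$. Except at the right endpoints, the examples are Ahlfors regular Cantor sets. Cai, Jeznach and Tolsa recently obtained comparability of the two measures for $n=2$ in the open ranges. We replace comparability by equality, treat all dimensions, and reach the flat endpoint, where no Ahlfors regular example exists.
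\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K\subset\R^n$, $n\ge2$, be a nonpolar compact set, and let $\Omega$ be the unbounded component of its complement. For $x\in\Omega$, the harmonic measure $\omega^x(F)$ of a Borel set $F\subset K$ is the probability that Brownian motion started at $x$ first meets $K$ at a point of $F$. As $x\to\infty$, the measures $\omega^x/\omega^x(K)$ converge to a probability measure $\omega_K$, the \emph{harmonic measure with pole at infinity}. This is the equilibrium measure of $K$, logarithmic if $n=2$ and Newtonian if $n\ge3$. By Harnack's inequality, each $\omega^x$ is comparable to $\omega_K$.

When $K$ is a fractal, $\omega_K$ tends to live on a small part of $K$. Write $\dim\omega_K$ for the infimum of the Hausdorff dimensions of the Borel sets of full measure. In the plane one always has $\dim\omega_K\le1$, by the theorems of Makarov \cite{Mak85} and Jones and Wolff \cite{JW88}. In higher dimensions $\dim\omega_K$ stays away from $n$ \cite{Bou87}, although it may exceed $n-1$ \cite{Wol95}. The inequality $\dim\omega_K<\dim K$, called \emph{dimension drop}, holds for large classes of self-similar and self-conformal Cantor sets \cite{Car85,Vol93,Bat96}. It has also been studied for \emph{$s$-Ahlfors regular} sets, that is, those with
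\[
 C^{-1}t^s\le\HH^s(K\cap B(x,t))\le Ct^s,\qquad x\in K,\quad 0<t\le\diam K.
\]
For such sets Azzam \cite{Azz20} proved that the dimension drops if $n-1<s<n$. Tolsa \cite{T24} proved that it drops if $K$ lies in a hyperplane and $n-3/2\le s<n-1$, and raised the question of whether $n-3/2$ is sharp. Quantitative results for non-flat sets can be found in \cite{CT26}.

In the opposite direction, David, Jeznach and Julia \cite{DJJ23} constructed Ahlfors regular Cantor sets of small dimension in the plane with
\begin{equation}\label{eq:comparable}
 C^{-1}\HH^s|_K\le\omega_K\le C\,\HH^s|_K .
\end{equation}
They also report an earlier unpublished example of Bishop, which is not Ahlfors regular. For $n\ge3$ they obtained \eqref{eq:comparable} with $s$ slightly larger than $n-2$, for sets made of $(n-2)$-spheres, and they left open the construction of Cantor sets with this property. Cai, Jeznach and Tolsa then found Ahlfors regular sets satisfying \eqref{eq:comparable} in $\R\subset\C$ for all $0<s<1/2$ \cite{CJT26a}, and in $\C$ for all $0<s<1$ \cite{CJT26b}.

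Our main result says that \eqref{eq:comparable} can be achieved with $C=1$, in every ambient dimension, and it gives the exact ranges of $s$. Let $\Pi=\R^{n-1}\times\{0\}$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $s>0$, and consider nonpolar compact sets $K\subset\R^n$ such that
\begin{equation}\label{eq:equal}
 \omega_K(F)=\HH^s(F)\qquad\text{for every Borel set }F\subset K.
\end{equation}
\begin{enumerate}
\item[(i)] Such a set exists in the hyperplane $\Pi$ if and only if $n-2<s\le n-\frac32$. If $n-2<s<n-\frac32$, it can be chosen to be an $s$-Ahlfors regular Cantor set.
\item[(ii)] Such a set exists in $\R^n$ if and only if $n-2<s\le n-1$. If $n-2<s<n-1$, it can be chosen to be an $s$-Ahlfors regular Cantor set.
\end{enumerate}
\end{theorem}

The normalization of $\HH^s$ plays no role, since $K$ can be dilated. For $n=2$ the theorem contains the main theorems of \cite{CJT26a,CJT26b}. It also gives a compact set $K\subset\R$ with $\omega_K=\HH^{1/2}|_K$, which by \cite{T24} cannot be Ahlfors regular. For $n\ge3$ it shows that the threshold of \cite{T24} is sharp, and it provides the Cantor sets sought in \cite{DJJ23}.

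Two other earlier works are closely related. Alpan and Goncharov obtained the analogue of \eqref{eq:comparable} for a gauge function of dimension zero \cite{AG14}. They asked whether a subset of $\R$ whose equilibrium measure equals a Hausdorff measure must have dimension zero \cite[Problem 10]{AG16}. With comparability in place of equality, \cite{DJJ23} gives a negative answer, and Theorem \ref{thm:main} gives one with equality itself. At the endpoint, Andrievskii \cite{And05} constructed a subset of $\R$ of dimension $1/2$ whose Green function is H\"older continuous with exponent $1/2$.

The necessity of the ranges in Theorem \ref{thm:main} rests on the following statement, which assumes no regularity of $K$.

\begin{theorem}\label{thm:singular}
Let $K\subset\R^n$ be a nonpolar compact set. Suppose either that $s>n-1$, or that $K\subset\Pi$ and $n-\frac32<s<n-1$. Then
\[
 \limsup_{t\to0}\frac{\omega_K(B(x,t))}{t^s}\in\{0,\infty\}\qquad\text{for $\omega_K$-a.e. }x.
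\]
Consequently, $\omega_K\perp\HH^s|_F$ for every Borel set $F$ with $\HH^s(F)<\infty$.
\end{theorem}

For $s>n-1$, mutual absolute continuity was ruled out by Azzam and Mourgoglou \cite{AM18} for uniform domains satisfying a nondegeneracy condition, and by Tolsa \cite{T21} under a local capacity density condition. Our proof uses a blow-up, as in \cite{AM18}, and a touching point, as in \cite{T24}. Jensen's formula replaces the capacity assumptions.

\subsection{Idea of the construction}

We borrow two ideas. From \cite{DJJ23} we take the principle that an imbalance of harmonic measure can be repaired by dilating the pieces of a Cantor set. From \cite{CJT26a,CJT26b} we take the use of very many children, arranged so as to imitate a simple model set. In those papers the measure is prescribed, and the points are moved until its potential is constant. This requires special configurations (Chebyshev nodes or roots of unity) and polynomial corrections. Here the measure is not prescribed, and the children sit on an arbitrary fine net.

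Our model set $D$ is a ball or a flat disk. We replace $D$ by small copies of itself centered on the net, and iterate. The radii of all the copies are unknowns. To each copy we attach a \emph{coarse density}: essentially, the largest value of $\omega(U)/(\diam U)^s$ among subsets $U$ whose size is comparable to that of the copy. We look for radii that make all these densities equal. Each radius is confined to an interval, and a fixed point theorem gives a configuration in which a child has the same density as its parent unless its radius is at an end of that interval.

The main point is to exclude the upper end. If the Green function is large near a child, then that child must be large, and so it absorbs a definite proportion of the Brownian paths passing nearby. A barrier turns this into the statement that the children together shield $D$ almost completely, as in a Faraday cage. Hence no child carries much mass. The same estimate shows that small sets meeting several children have lower density than the parent. So the common coarse density is the largest density over \emph{all} sets, and it is attained on a fixed proportion of every copy. These two facts give \eqref{eq:equal}.

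At the endpoint $s=n-3/2$ the net must become finer towards the rim of the disk, so each copy has infinitely many children. Small sets at the rim then no longer have small density. The argument survives because, for the equilibrium measure of the disk, their density is asymptotically at most $2/\pi$ times that of the whole disk.

\subsection{Notation and conventions}

Balls $B(x,t)$ are open, $\vol_m$ is the volume of the unit ball of $\R^m$ (with $\vol_0=1$), and $\|\mu\|$ is the total mass of $\mu$. All sets that we measure are Borel. We define $\HH^s$ and the premeasures $\HH^s_t$, $0<t\le\infty$, using the sums $\sum_i(\diam U_i)^s$. Throughout,
\[
 \gamma=s-(n-2).
\]
In Sections \ref{sec:prelim} and \ref{sec:one}, the letters $c$ and $C$ stand for positive constants depending only on $n$ and $s$. Any other dependence is indicated.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the facts we need about the model sets and the coarse density. Section \ref{sec:one} treats one parent and its children; its main result is Lemma \ref{lem:key}. Section \ref{sec:main} carries out the fixed point argument and produces the examples, in Theorem \ref{thm:existence}. Section \ref{sec:sharp} proves Theorem \ref{thm:singular} and completes the proof of Theorem \ref{thm:main}.

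\subsection{AI disclosure}

This paper, including its proofs, was written by an AI system. It has not been checked by a human referee.

\section{The model sets and preliminary estimates}\label{sec:prelim}

\subsection{Potential theory}

The following facts are classical; see \cite{ArG01,Lan72}. Put
\[
 \Phi(x)=\int_1^{|x|}t^{1-n}\,dt,\qquad I(\mu)=\iint\Phi(x-y)\,d\mu(x)\,d\mu(y).
\]
The \emph{Riesz measure} of a subharmonic function $u$ is $\Delta u/(n\vol_n)$, so that $\Phi*\mu$ has Riesz measure $\mu$.

For a nonpolar compact set $E$, the measure $\omega_E$ is the unique maximizer of $I$ among probability measures on $E$. It does not charge polar sets. The Green function
\[
 G_E=\Phi*\omega_E-I(\omega_E)
\]
is nonnegative and subharmonic in $\R^n$, is positive in the unbounded component of $\R^n\setminus E$, and vanishes on $E$ outside a polar set. Conversely, a probability measure on $E$ whose potential is a finite constant on $E$ equals $\omega_E$. Compact sets of finite $\HH^{n-2}$ measure are polar. A polar subset of the boundary may be ignored in the maximum principle for subharmonic functions that are bounded above.

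If $u\ge0$ is subharmonic near $\overline B(x,t)$, with Riesz measure $\mu$, then Jensen's formula reads
\begin{equation}\label{eq:jensen}
 \text{mean of $u$ on }\partial B(x,t)=u(x)+\int_0^t\mu(B(x,\tau))\,\tau^{1-n}\,d\tau.
\end{equation}
In particular, if $u$ is subharmonic near $\overline B(x,2t)$,
\begin{equation}\label{eq:mass}
 \mu(\overline B(x,t))\le Ct^{n-2}\Big(\sup_{\overline B(x,2t)}u-u(x)\Big).
\end{equation}

\subsection{The model sets}

Until the end of Section \ref{sec:main} we work in one of the following three cases:
\[
\begin{array}{lllll}
 \text{(A)}& D=\overline B(0,1), & \alpha=1, & 0<\gamma<1, & \Gamma=\varnothing;\\[2pt]
 \text{(B)}& D=\Pi\cap\overline B(0,1),\quad & \alpha=\frac12,\quad & 0<\gamma<\frac12,\quad & \Gamma=\varnothing;\\[2pt]
 \text{(C)}& D=\Pi\cap\overline B(0,1), & \alpha=\frac12, & \gamma=\frac12, & \Gamma=\Pi\cap\partial B(0,1).
\end{array}
\]
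The set $\Gamma$ is polar and $\HH^s(\Gamma)=0$. We write $D^*=D\setminus\Gamma$, $g=G_D$ and $\nu=\omega_D$.

In case (A), $g=\max\{\Phi,0\}$. In cases (B) and (C), the classical formulas for a conducting disk, in oblate spheroidal coordinates, are
\begin{equation}\label{eq:disk}
 g(x)=\int_0^{\xi(x)}\frac{dt}{(1+t^2)^{(n-1)/2}},\qquad d\nu=\frac{2}{n\vol_n}\,\frac{dx'}{\sqrt{1-|x'|^2}}.
\end{equation}
Here $dx'$ is Lebesgue measure on $D\subset\Pi$, and $\xi\ge0$ is given by
\[
 \xi^2=\tfrac12\Big(b+\sqrt{b^2+4x_n^2}\Big),\qquad b=|x|^2-1.
\]
Note that $b_+\le\xi^2\le b_++|x_n|$ and $\xi^2(\xi^2-b)=x_n^2$. Thus in all cases $g$ is continuous and
\begin{equation}\label{eq:g-holder}
 g(x)\le C\dist(x,D)^\alpha,\qquad |x|\le2.
\end{equation}
In cases (B) and (C) we also have, for every $L>1$,
\begin{equation}\label{eq:g-flat}
 g(x)\le\frac{|x_n|}{\sqrt{1-|x|^2}}\quad\text{if }|x|<1,\qquad g(x)\ge c(L)\sqrt{|x|^2-1}\quad\text{if }1\le|x|\le L.
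\end{equation}

Since $\nu(D)=2^{-s}(\diam D)^s$, the next lemma compares small sets with the whole of $D$.

\begin{lemma}[Small sets have lower density]\label{lem:small}
There is $\kappa\in(0,1/4)$, depending only on $n$ and $s$, such that
\[
 \nu(U)\le\tfrac23\,2^{-s}(\diam U)^s\qquad\text{whenever }\diam U\le2\kappa.
\]
\end{lemma}

\begin{proof}
We may assume that $U\subset D$ is compact. Let $t=\diam U$. The terms $o(\cdot)$ below refer to $t\to0$ and are uniform in $U$. In cases (A) and (B), \eqref{eq:mass} and \eqref{eq:g-holder} give $\nu(U)\le Ct^{n-2+\alpha}=o(t^s)$.

Consider case (C), where $s=n-3/2$. If $U$ meets $B(0,1-\sqrt t)$, then \eqref{eq:disk} gives $\nu(U)\le Ct^{n-1}t^{-1/4}=o(t^s)$. Otherwise, let $A(\rho)$ be the $(n-2)$-dimensional surface measure of $U\cap\partial B(0,\rho)$. Then
\[
 \nu(U)\le(1+o(1))\,\frac{\sqrt2}{n\vol_n}\int_{1-\sqrt t}^1\frac{A(\rho)}{\sqrt{1-\rho}}\,d\rho.
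\]
Apply the isodiametric inequality to the projection of $U\cap\partial B(0,\rho)$ onto the tangent space of the sphere $\Pi\cap\partial B(0,\rho)$ at one of its points, and also to $U$ itself. This gives
\[
 A(\rho)\le a_1:=(1+o(1))\,\vol_{n-2}(t/2)^{n-2},\qquad \int A(\rho)\,d\rho\le a_2:=\vol_{n-1}(t/2)^{n-1}.
\]
For $n=2$ the first bound just says that the section has at most one point. Under these two constraints the integral is largest when $A=a_1$ on $[1-a_2/a_1,1]$, and its value is then $2\sqrt{a_1a_2}$. Since $n\vol_n=2\pi\vol_{n-2}$ and $\vol_{n-1}\le2\vol_{n-2}$, we get
\[
 \nu(U)\le\frac{1+o(1)}{\pi}\Big(\frac{2\vol_{n-1}}{\vol_{n-2}}\Big)^{1/2}(t/2)^s\le\Big(\frac2\pi+o(1)\Big)(t/2)^s .
\]
As $2/\pi<2/3$, the lemma follows.
\end{proof}

\subsection{The coarse density}

Fix $\kappa$ as in Lemma \ref{lem:small}. For a finite measure $\mu$ supported in a closed ball of radius $\rho>0$, define
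\[
 \Theta_\rho(\mu)=\sup_U\frac{\mu(U)}{\max\{\diam U,\kappa\rho\}^s}.
\]
Directly from the definition,
\begin{equation}\label{eq:theta-mass}
 (\kappa\rho)^s\,\Theta_\rho(\mu)\le\|\mu\|\le(2\rho)^s\,\Theta_\rho(\mu).
\end{equation}

\begin{lemma}[Continuity of the coarse density]\label{lem:theta}
The supremum defining $\Theta_\rho(\mu)$ is attained at a compact set. If $\rho_i\to\rho>0$ and $\mu_i\rightharpoonup\mu$, with all supports in a fixed ball, then $\Theta_{\rho_i}(\mu_i)\to\Theta_\rho(\mu)$.
\end{lemma}

\begin{proof}
It suffices to use nonempty compact subsets $U$ of a fixed closed ball. Choose $U_i$ within $1/i$ of the supremum for $\Theta_{\rho_i}(\mu_i)$. Every subsequence has a further subsequence along which $U_i$ converges in the Hausdorff distance to a compact set $U$. Along it, $\diam U_i\to\diam U$ and $\limsup\mu_i(U_i)\le\mu(U)$. This proves upper semicontinuity and, for a constant sequence, the existence of a maximizer. For lower semicontinuity, note that $\liminf\mu_i(U')\ge\mu(U)$ for every open set $U'\supset U$, and that $\diam U'$ can be taken arbitrarily close to $\diam U$.
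\end{proof}

\subsection{Functions close to the model Green function}

\begin{lemma}[Comparison of Riesz measures]\label{lem:compare}
There is $\ve_0>0$, depending only on $n$ and $s$, with the following property. Let $u$ be subharmonic in $B(0,2)$, with Riesz measure $\mu$ supported in $D$.
\begin{enumerate}
\item[(a)] If $|u-g|\le\ve_0$ a.e. in $B(0,2)$, then $\Theta_1(\mu)\ge\frac34\,2^{-s}$.
\item[(b)] Let $U\subset D$ have diameter $t\in(0,\kappa]$. If $|u-g|\le\ve_0t^\gamma$ a.e. in the $t$-neighborhood of $U$, then $\mu(U)\le\frac34\,2^{-s}t^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\chi\in C_c^\infty(B(0,2))$ we have $\int\chi\,d\mu-\int\chi\,d\nu=(n\vol_n)^{-1}\int(u-g)\Delta\chi\,dx$. In (a), a fixed $\chi$ equal to $1$ on $D$ gives $\|\mu\|\ge1-C\ve_0\ge3/4$, and we apply \eqref{eq:theta-mass}.

In (b), fix $\beta\in(0,1/2)$ with $\frac23(1+2\beta)^s\le\frac7{10}$. Take $0\le\chi\le1$ equal to $1$ on $U$ and supported in the $\beta t$-neighborhood of $U$, with $|\Delta\chi|\le Ct^{-2}$. By Lemma \ref{lem:small},
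\[
 \mu(U)\le\tfrac7{10}\,2^{-s}t^s+C\ve_0t^{\gamma+n-2}\le\tfrac34\,2^{-s}t^s
\]
if $\ve_0$ is small enough.
\end{proof}

Using \eqref{eq:g-holder} and $\gamma\le\alpha$, fix $\ve\in(0,1/2)$ such that
\begin{equation}\label{eq:eps}
 \ve g(x)\le\tfrac12\ve_0\min\{1,\dist(x,D)^\gamma\},\qquad|x|\le2.
\end{equation}

\begin{lemma}[Normalization]\label{lem:normalize}
There is $L\ge10$, depending only on $n$ and $s$, such that every positive harmonic function in $\{1<|x|<L^2\}$ has a constant multiple $u$ with
\begin{equation}\label{eq:normalized}
 (1-\ve)g\le u\le g\qquad\text{on }\partial B(0,L).
\end{equation}
\end{lemma}

\begin{proof}
For positive harmonic functions $v$ in this annulus, the ratio of the maximum to the minimum of $v$ on $\partial B(0,L)$ tends to $1$ as $L\to\infty$, uniformly in $v$. Indeed, otherwise Harnack's inequality would give a sequence of functions $v(Lx)/v(Le_1)$ converging to a positive harmonic function in $\R^n\setminus\{0\}$ that is not radial. There is no such function, by the theorems of B\^ocher and Liouville \cite[Chapter 3]{ABR01}. Now apply this observation to the given function and to $g$.
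\end{proof}

Fix this $L$ and set $R=L^2$. We call $u$ \emph{admissible} if it is nonnegative and subharmonic in $B(0,R)$, and positive and harmonic in $B(0,R)\setminus D$. We call it \emph{normalized} if it also satisfies \eqref{eq:normalized}. In that case the maximum principle gives
\begin{equation}\label{eq:lower}
 (1-\ve)g\le u\le C\qquad\text{in }\overline B(0,L).
\end{equation}
The next lemma will start our induction.

\begin{lemma}[An undivided copy of $D$]\label{lem:leaf}
Let $u$ be admissible, with Riesz measure $\mu$. If $u=0$ on $D$ outside a polar set, then $\mu(U)\le\Theta_1(\mu)(\diam U)^s$ for every set $U$.
\end{lemma}

\begin{proof}
We may assume that $u$ is normalized and that $U\subset D$. Since $u$ is upper semicontinuous, the maximum principle gives $u\le g$ in $B(0,L)\setminus D$. Together with \eqref{eq:lower}, this yields $|u-g|\le\ve g$ a.e. in $B(0,L)$. For $0<\diam U\le\kappa$ the claim now follows from \eqref{eq:eps} and Lemma \ref{lem:compare}. For a single point it follows by a limit, and for $\diam U\ge\kappa$ it holds by the definition of $\Theta_1$.
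\end{proof}

\section{The estimate for one generation}\label{sec:one}

\subsection{The net and the key lemma}

Let $\eta\in(0,10^{-3})$. We define the local spacing of the children by
\[
 h(x)=\eta\quad\text{in cases (A) and (B)},\qquad h(x)=\eta\,(1-|x|^2)^2\quad\text{in case (C)}.
\]
In case (C), $h$ is $2\eta$-Lipschitz in the unit ball and $h(x)\le4\eta(1-|x|)$ there. Hence, in all cases,
\begin{equation}\label{eq:slow}
 x\in D^*,\quad|y-x|\le100h(x)\quad\Longrightarrow\quad y\notin\Gamma\ \text{ and }\ \tfrac12h(x)\le h(y)\le2h(x).
\end{equation}

Let $Z\subset D^*$ be a maximal set such that the balls $B(z,h(z))$, $z\in Z$, are pairwise disjoint and contained in $B(0,1)$. For each $t>0$, only finitely many $z\in Z$ have $h(z)>t$. So $Z$ is finite in cases (A) and (B), and it accumulates only on $\Gamma$ in case (C). Moreover,
\begin{equation}\label{eq:net}
 \text{for every $x\in D^*$ there is $z\in Z$ with }|x-z|\le3h(z).
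\end{equation}
In cases (A) and (B) this follows by testing maximality with the point $(1-\eta)x$. In case (C) we test it with $x$ and use \eqref{eq:slow}.

\begin{lemma}[Key induction lemma]\label{lem:key}
If $\eta$ is small enough, depending only on $n$ and $s$, there are numbers
\[
 0<r_z^-<r_z^+:=h(z)/R,\qquad z\in Z,
\]
with the following property. Let $r_z\in[r_z^-,r_z^+]$ and $D_z=z+r_zD$. Let $u$ be an admissible function whose Riesz measure $\mu$ is concentrated on $\bigcup_zD_z$, and put
\[
 \mu_z=\mu|_{D_z},\qquad\theta=\Theta_1(\mu),\qquad\theta_z=\Theta_{r_z}(\mu_z).
\]
Assume that for every $z\in Z$:
\begin{enumerate}
\item[(H1)] $u$ vanishes at some point of $D_z$;
\item[(H2)] $\mu_z(U)\le\theta_z(\diam U)^s$ for every set $U$;
\item[(H3)] if $\theta_z>\theta$, then $r_z=r_z^+$;
\item[(H4)] if $\theta_z<\theta$, then $r_z=r_z^-$.
\end{enumerate}
Then $\theta_z=\theta$ for all $z\in Z$, and $\mu(U)\le\theta(\diam U)^s$ for every set $U$.
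\end{lemma}

The numbers $r_z^-$ will be chosen last. In the next three lemmas we keep the notation above, but we assume only that $0<r_z\le r_z^+$ and that (H1)--(H3) hold. Multiplying $u$ by a constant, we also assume that it is normalized. By \eqref{eq:lower}, \eqref{eq:mass} and \eqref{eq:theta-mass},
\begin{equation}\label{eq:C0}
 \theta\le C_0,
\end{equation}
where $C_0$ depends only on $n$ and $s$. Recall that the constants $c$ and $C$ do not depend on $\eta$.

\subsection{Estimates near one child}

For $a\in(0,1]$, let
\[
 \phi(a)=\int_0^1\min\{t,a\}^s\,t^{1-n}\,dt.
\]
Since $\gamma>0$, the function $\phi$ is increasing, $\phi\le1/\gamma$, and $\phi(a)\to0$ as $a\to0$. Note also that $u$ is harmonic in the connected open set
\begin{equation}\label{eq:W}
 W=B(0,R)\setminus\Big(\Gamma\cup\bigcup_{z\in Z}\overline B(z,h(z)/8)\Big),
\end{equation}
which does not depend on the radii $r_z$.

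\begin{lemma}[Size of $u$ near a child]\label{lem:child}
There is $C_1$, depending only on $n$ and $s$, such that for all $z\in Z$,
\[
 \sup_{\overline B(z,3h(z))}u\le C_1\,\theta_z\,h(z)^\gamma\,\phi\big(r_z/h(z)\big).
\]
\end{lemma}

\begin{proof}
Write $h=h(z)$. By (H1) there is $y_z\in D_z$ with $u(y_z)=0$. In $B(z,h)$ we have $\mu=\mu_z$. By \eqref{eq:jensen} and (H2), the mean of $u$ on $S=\partial B(y_z,h/2)$ is therefore at most
\[
 \theta_z\int_0^{h}\min\{2t,2r_z\}^s\,t^{1-n}\,dt=2^s\theta_zh^\gamma\phi(r_z/h).
\]

Let $Q_{z'}=B(z',h(z')/4)$ for $z'\in Z$, and let $Y=B(z,5h)\setminus\bigcup_{z'}Q_{z'}$. Then $S\subset Y$. By \eqref{eq:slow}, every $Q_{z'}$ that meets $B(z,20h)$ satisfies $h/2\le h(z')\le2h$. Join two points of $Y$ by a segment, and replace each chord of a ball $Q_{z'}$ by a shortest arc of $\partial Q_{z'}$. The resulting curve has length at most $5\pi h$ and stays at distance at least $h/16$ from the complement of $W$. By Harnack's inequality, $\sup_Yu\le C\inf_Yu$. So the required bound holds on $Y$. If $Q_{z'}$ meets $\overline B(z,3h)$, then $\partial Q_{z'}\subset Y$, and the bound extends to $Q_{z'}$ by the maximum principle.
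\end{proof}

\begin{lemma}[Large values force absorption]\label{lem:absorb}
For each $\delta\in(0,1)$ there is $c_\delta\in(0,1)$, depending only on $n$, $s$ and $\delta$, such that for all $x\in D^*$,
\[
 u(x)>\delta h(x)^\gamma\quad\Longrightarrow\quad(1+c_\delta)\,u(x)\le\sup_{\overline B(x,16h(x))}u.
\]
\end{lemma}

\begin{proof}
Take $z$ as in \eqref{eq:net} and write $h=h(z)$, so that $h/2\le h(x)\le2h$. We first show that $r_z\ge a_\delta h$, with $a_\delta>0$ depending only on $n$, $s$ and $\delta$. This is clear if $r_z=r_z^+$. Otherwise $\theta_z\le\theta\le C_0$ by (H3) and \eqref{eq:C0}, and Lemma \ref{lem:child} gives
\[
 \delta(h/2)^\gamma<u(x)\le C_0C_1h^\gamma\phi(r_z/h).
\]
The claim follows because $\phi(a)\to0$ as $a\to0$.

Lemma \ref{lem:child} also gives $u(x)\le C\theta_zh^\gamma$. Hence, by \eqref{eq:theta-mass},
\[
 \|\mu_z\|\ge\theta_z(\kappa a_\delta h)^s\ge c\,a_\delta^s\,h^{n-2}u(x).
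\]
Since $D_z\subset\overline B(x,4h)$ and $8h\le16h(x)$, the lemma follows from \eqref{eq:mass} with $t=4h$.
\end{proof}

\subsection{The barrier}

Define
\[
 p(x)=\eta^\gamma\quad\text{in cases (A) and (B)},\qquad p(x)=\eta^{1/2}(1-|x|^2)\quad\text{in case (C)}.
\]
The function $p$ is superharmonic in $\R^n$, satisfies $p\le1$, and equals $h^\gamma$ on $D$.

\begin{lemma}[The children shield $D$]\label{lem:barrier}
Let $\delta\in(0,1)$ and $\Psi=(1+\ve)g+\delta p$. If $\eta$ is small enough, depending only on $n$, $s$ and $\delta$, then $u\le\Psi$ in $B(0,L)\setminus\Gamma$. Moreover,
\begin{equation}\label{eq:child-mass}
 \|\mu_z\|\le C\delta\,h(z)^s\qquad\text{for all }z\in Z.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Psi$ is continuous, is superharmonic outside $D$, and equals $\delta h^\gamma$ on $D$. Also $\Psi\ge g$ in $\overline B(0,L)$. This is obvious in cases (A) and (B), and in case (C) it follows from \eqref{eq:g-flat} when $\eta$ is small.

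We claim that, for small $\eta$,
\begin{equation}\label{eq:osc}
 \Psi(y)\le(1+c_\delta/2)\,\Psi(x)\qquad\text{if }x\in D^*\text{ and }|y-x|\le16h(x).
\end{equation}
In cases (A) and (B), $p(y)=p(x)$, and \eqref{eq:g-holder} gives $g(y)\le C\eta^{\alpha-\gamma}p(x)$, where $\alpha>\gamma$. In case (C), let $d=1-|x|^2$. Then $|y-x|\le16\eta d^2$, so $1-|y|^2$ differs from $d$ by at most $C\eta d$. By \eqref{eq:g-flat},
\[
 p(y)\le(1+C\eta)\,p(x),\qquad g(y)\le C\eta\,d^{3/2}\le C\eta^{1/2}p(x).
\]
Since $\Psi(x)=\delta p(x)$ and $c_\delta$ does not depend on $\eta$, this proves \eqref{eq:osc} in all cases.

Fix $\tau>0$ and put
\[
 \lambda=\max\Big\{1,\ \sup_{D^*}\frac{u}{\Psi+\tau}\Big\}<\infty.
\]
The function $u-\lambda(\Psi+\tau)$ is upper semicontinuous in $\overline B(0,L)$, subharmonic in $B(0,L)\setminus D$, and nonpositive on $D^*\cup\partial B(0,L)$. As $\Gamma$ is polar, it is nonpositive in $B(0,L)\setminus\Gamma$.

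Now let $x\in D^*$. Either $u(x)\le\Psi(x)$, or Lemma \ref{lem:absorb} applies. In the second case $\overline B(x,16h(x))$ misses $\Gamma$ by \eqref{eq:slow}, so \eqref{eq:osc} gives
\[
 u(x)\le q\lambda\,(\Psi(x)+\tau),\qquad q=\frac{1+c_\delta/2}{1+c_\delta}<1.
\]
Thus $\lambda\le\max\{1,q\lambda\}$, which forces $\lambda=1$. Letting $\tau\to0$, we get $u\le\Psi$ in $B(0,L)\setminus\Gamma$.

By \eqref{eq:osc} it follows that $u\le2\delta h(z)^\gamma$ on $\overline B(z,h(z))$. So \eqref{eq:child-mass} follows from \eqref{eq:mass} with $x=z$ and $t=h(z)/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
We choose $\delta$ first, subject to three smallness conditions below that involve only $n$ and $s$. Then we take $\eta$ as in Lemma \ref{lem:barrier}, and finally we choose the numbers $r_z^-$.

By \eqref{eq:lower} and Lemma \ref{lem:barrier},
\begin{equation}\label{eq:close}
 |u-g|\le\ve g+\delta p_+\qquad\text{a.e. in }B(0,L).
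\end{equation}
If $\delta\le\ve_0/2$, then \eqref{eq:eps} and Lemma \ref{lem:compare}(a) give
\begin{equation}\label{eq:theta-low}
 \theta\ge\tfrac34\,2^{-s}.
\end{equation}

Suppose that $\theta_z>\theta$ for some $z$. Then $r_z=h(z)/R$ by (H3), and \eqref{eq:theta-mass} and \eqref{eq:child-mass} give $\theta_z\le C\delta(R/\kappa)^s$. For small $\delta$ this contradicts \eqref{eq:theta-low}.

Next, $u\ge c$ on $\partial B(0,L)$. Harnack's inequality in the fixed domain $W$ of \eqref{eq:W} therefore gives numbers $m_z>0$, independent of $u$ and of the radii, such that $\sup_{\overline B(z,3h(z))}u\ge m_z$. Choose $r_z^-\in(0,r_z^+)$ so small that
\[
 C_0C_1h(z)^\gamma\phi\big(r_z^-/h(z)\big)<m_z.
\]
If $\theta_z<\theta$, then $\theta_z\le C_0$, and $r_z=r_z^-$ by (H4). This contradicts Lemma \ref{lem:child}. Hence $\theta_z=\theta$ for all $z$.

It remains to bound $\mu(U)$. We may assume that $U\subset\bigcup_zD_z$, and we set $t=\diam U$. If $t\ge\kappa$, we use the definition of $\theta$. If $U$ lies in a single $D_z$, we use (H2). Otherwise $t<\kappa$, and $U$ meets some $D_z$ and also the complement of $B(z,h(z))$. Then $t\ge h(z)/2$, and the $t$-neighborhood of $U$ lies in $B(z,3t)$. In this neighborhood,
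\[
 p\le h(z)^\gamma+Ct\le Ct^\gamma,\qquad\ve g\le\tfrac12\ve_0t^\gamma,
\]
the latter by \eqref{eq:eps}. For small $\delta$, \eqref{eq:close} allows us to apply Lemma \ref{lem:compare}(b). With \eqref{eq:theta-low} we obtain $\mu(U)\le\frac34\,2^{-s}t^s\le\theta t^s$.
\end{proof}

\section{The main construction}\label{sec:main}

\subsection{The tree of copies}

Fix $\eta$, $Z$ and $r_z^\pm$ as in Lemma \ref{lem:key}. We index the copies of $D$ by finite words $w$ in the alphabet $Z$, and write $|w|$ for the length of $w$. Let $\mathcal X$ be the set of all families $\rr=(r_{wz})$, indexed by a word $w$ and a letter $z$, with $r_{wz}\in[r_z^-,r_z^+]$. In the product topology, $\mathcal X$ is a compact, convex, metrizable subset of a locally convex space.

Given $\rr\in\mathcal X$, set $x_\varnothing=0$, $\rho_\varnothing=1$, and
\[
 x_{wz}=x_w+\rho_wz,\qquad\rho_{wz}=\rho_wr_{wz}.
\]
Define
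\[
 D_w=x_w+\rho_wD,\qquad\Gamma_w=x_w+\rho_w\Gamma,\qquad E_N=\overline{\bigcup_{|w|=N}D_w},\qquad E=\bigcap_{N\ge0}E_N.
\]
We write $D_w(\rr)$, $E_N(\rr)$, and so on, when the dependence on $\rr$ matters.

We have $D_{wz}\subset D_w$ and $\rho_w\le R^{-|w|}$. Every $D_w$ meets $E$, so the Hausdorff distance $d_H$ satisfies
\begin{equation}\label{eq:dH}
 d_H(E_N,E_m)\le d_H(E,E_m)\le2R^{-m},\qquad N\ge m.
\end{equation}
Since $B(x_{wz},R\rho_{wz})\subset x_w+\rho_wB(z,h(z))\subset B(x_w,\rho_w)$, the balls $B(x_w,R\rho_w)$ of any one generation are pairwise disjoint. Consequently,
\begin{equation}\label{eq:isolated}
 E_N\cap B(x_w,R\rho_w)\subset D_w,\qquad|w|\le N.
\end{equation}
The children of $D_w$ accumulate only on $\Gamma_w$. By induction on $N$,
\begin{equation}\label{eq:rims}
 E_N\subset\bigcup_{|w|=N}D_w\ \cup\bigcup_{|w|<N}\Gamma_w.
\end{equation}
Finally, $\R^n\setminus E_N$ is connected, because $E_N$ is either a compact subset of $\Pi$ or a finite union of disjoint closed balls.

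\subsection{Finitely many generations}

For $|w|\le N$, put
\[
 \theta_w^N(\rr)=\Theta_{\rho_w}\big(\omega_{E_N}|_{D_w}\big).
\]

\begin{lemma}[Continuous dependence on the radii]\label{lem:continuity}
For fixed $N$, the set $E_N(\rr)$, the measure $\omega_{E_N(\rr)}$ and each number $\theta^N_w(\rr)$ depend continuously on $\rr\in\mathcal X$. Here we use the Hausdorff distance for sets and weak convergence for measures.
\end{lemma}

\begin{proof}
Let $\rr^i\to\rr$. For each $t>0$, only finitely many words $z_1\dots z_m$ satisfy $\prod_jr^+_{z_j}>t$. Hence $\rho_w(\rr^i)\to\rho_w(\rr)$ uniformly in $w$, and $x_w(\rr^i)\to x_w(\rr)$ uniformly for $|w|\le N$. Thus $E_N(\rr^i)\to E_N(\rr)$.

Write $\omega^i=\omega_{E_N(\rr^i)}$ and $\omega=\omega_{E_N(\rr)}$. By \eqref{eq:rims}, $\omega$ is concentrated on $\bigcup_{|w|=N}D_w(\rr)$. By dominated convergence, the normalized restriction $\sigma$ of $\omega$ to finitely many of these sets can be chosen with $I(\sigma)$ as close to $I(\omega)$ as we wish. Transport $\sigma$ to a measure $\sigma^i$ on $E_N(\rr^i)$, using on each $D_w(\rr)$ the translation and dilation that maps it onto $D_w(\rr^i)$. Then $I(\sigma^i)\to I(\sigma)$. Indeed, distinct pieces are at positive distance from each other, and within one piece we can use the identity $\Phi(ax)=a^{2-n}\Phi(x)+\Phi(ae_1)$ for $a>0$. It follows that $\liminf I(\omega^i)\ge I(\omega)$.

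Every weak limit point of $(\omega^i)$ is a probability measure on $E_N(\rr)$. Since $I$ is upper semicontinuous, its energy is at least $I(\omega)$, so it equals $\omega$. Hence $\omega^i\rightharpoonup\omega$.

Finally, fix $w$ with $|w|\le N$. Take a continuous function $\chi$ equal to $1$ on $B(x_w(\rr),2\rho_w(\rr))$ and supported in $B(x_w(\rr),3\rho_w(\rr))$. By \eqref{eq:isolated}, for large $i$,
\begin{equation}\label{eq:restrict}
 \omega^i|_{D_w(\rr^i)}=\chi\,\omega^i\rightharpoonup\chi\,\omega=\omega|_{D_w(\rr)}.
\end{equation}
Lemma \ref{lem:theta} now gives $\theta_w^N(\rr^i)\to\theta_w^N(\rr)$.
\end{proof}

\begin{lemma}[Choice of the radii]\label{lem:fixed}
For every $N\ge1$ there are $\rr^N\in\mathcal X$ and $\theta^N\in[2^{-s},\kappa^{-s}]$ such that $\theta_w^N(\rr^N)=\theta^N$ whenever $|w|\le N$, and
\[
 \omega_{E_N(\rr^N)}(U)\le\theta^N(\diam U)^s\qquad\text{for every set }U.
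\]
\end{lemma}

\begin{proof}
Define $T:\mathcal X\to\mathcal X$ by
\[
 T(\rr)_{wz}=\min\Big\{r_z^+,\ \max\big\{r_z^-,\ r_{wz}+\theta^N_{wz}(\rr)-\theta^N_w(\rr)\big\}\Big\}\qquad\text{if }|w|<N,
\]
and $T(\rr)_{wz}=r_{wz}$ otherwise. This map is continuous by Lemma \ref{lem:continuity}. By the Schauder--Tychonoff theorem it has a fixed point $\rr^N$. We work with this family and abbreviate $\theta_w=\theta_w^N(\rr^N)$ and $\omega=\omega_{E_N}$. For $|w|<N$, the fixed point equation gives
\begin{equation}\label{eq:faces}
 \theta_{wz}>\theta_w\ \Longrightarrow\ r_{wz}=r_z^+,\qquad\theta_{wz}<\theta_w\ \Longrightarrow\ r_{wz}=r_z^-.
\end{equation}

For $|w|\le N$, consider
\[
 u_w(y)=\rho_w^{-\gamma}\,G_{E_N}(x_w+\rho_wy),\qquad y\in B(0,R).
\]
This function is admissible, by \eqref{eq:isolated} and the connectedness of $\R^n\setminus E_N$. Its Riesz measure is $\mu(U)=\rho_w^{-s}\omega(x_w+\rho_wU)$. Hence $\Theta_1(\mu)=\theta_w$, and if $|w|<N$, then $\Theta_{r_{wz}}(\mu|_{z+r_{wz}D})=\theta_{wz}$.

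We prove by downward induction on $|w|$ that
\begin{equation}\label{eq:frostman-w}
 \omega(U\cap D_w)\le\theta_w(\diam U)^s\qquad\text{for every set }U.
\end{equation}
For $|w|=N$ this is Lemma \ref{lem:leaf}, applied to $u_w$. Let $|w|<N$, and assume \eqref{eq:frostman-w} for all the words $wz$. We check the hypotheses of Lemma \ref{lem:key} for $u_w$ and the radii $r_{wz}$. By \eqref{eq:rims}, the Riesz measure of $u_w$ is concentrated on $\bigcup_z(z+r_{wz}D)$. Each $D_{wz}$ contains a nonpolar part of $E_N$, and so a zero of $G_{E_N}$; this is (H1). The induction hypothesis is (H2), and \eqref{eq:faces} gives (H3) and (H4). Lemma \ref{lem:key} now yields \eqref{eq:frostman-w} for $w$, and also $\theta_{wz}=\theta_w$ for all $z$.

Thus all the numbers $\theta_w$ are equal to $\theta^N:=\theta_\varnothing$, which lies in $[2^{-s},\kappa^{-s}]$ by \eqref{eq:theta-mass}. The last assertion is \eqref{eq:frostman-w} for the empty word.
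\end{proof}

\subsection{The limit set}

\begin{lemma}[Passage to the limit]\label{lem:limit}
There are $\rr\in\mathcal X$ and $\theta>0$ such that $E=E(\rr)$ is nonpolar and
\begin{equation}\label{eq:limit}
 \omega_E(U)\le\theta(\diam U)^s\ \text{ for every set }U,\qquad\Theta_{\rho_w}(\omega_E|_{D_w})=\theta\ \text{ for every word }w.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_N=\omega_{E_N(\rr^N)}$. Along a subsequence, $\rr^N\to\rr$, $\theta^N\to\theta>0$ and $\omega_N\rightharpoonup\omega$. By \eqref{eq:dH} and Lemma \ref{lem:continuity}, $E_N(\rr^N)\to E(\rr)=E$. So $\omega$ is a probability measure on $E$. Passing to the limit on open neighborhoods of $U$, we get $\omega(U)\le\theta(\diam U)^s$. As in \eqref{eq:restrict}, $\omega_N|_{D_w(\rr^N)}\rightharpoonup\omega|_{D_w(\rr)}$, and so $\Theta_{\rho_w}(\omega|_{D_w})=\theta$ by Lemma \ref{lem:theta}.

It remains to identify $\omega$. Since $s>n-2$, the growth bounds imply that
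\[
 \int_{B(x,t)}|\Phi(x-y)|\,d(\omega_N+\omega)(y)\to0\qquad\text{as }t\to0,
\]
uniformly in $x$ and $N$. Hence the potentials $\Phi*\omega_N$ are continuous and converge locally uniformly to $\Phi*\omega$. Each $\Phi*\omega_N$ is constant on $E_N(\rr^N)$ outside a polar set, hence on a dense subset, hence on all of $E_N(\rr^N)$. Therefore $\Phi*\omega$ is a finite constant on $E$. It follows that $E$ is nonpolar and $\omega=\omega_E$.
\end{proof}

\begin{theorem}\label{thm:existence}
In each of the cases \textup{(A)}, \textup{(B)} and \textup{(C)} there is a nonpolar compact set $K$ with $\omega_K=\HH^s|_K$. In cases \textup{(B)} and \textup{(C)} it is contained in $\Pi$. In cases \textup{(A)} and \textup{(B)} it is an $s$-Ahlfors regular Cantor set.
\end{theorem}

\begin{proof}
Take $E$ and $\theta$ from Lemma \ref{lem:limit}, and let $\omega=\omega_E$. We show that $\omega=\theta\HH^s|_E$. The set $K=\theta^{1/s}E$ then satisfies $\omega_K=\HH^s|_K$.

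The first part of \eqref{eq:limit} gives $\omega\le\theta\HH^s|_E$, so it suffices to prove that $\theta\HH^s(E)\le1$. Let $E'=\bigcap_N\bigcup_{|w|=N}D_w$. By \eqref{eq:rims}, $\HH^s(E\setminus E')=0$. By \eqref{eq:theta-mass} and \eqref{eq:limit},
\begin{equation}\label{eq:cylinder}
 \theta(\kappa\rho_w)^s\le\omega(D_w)\le\theta(2\rho_w)^s.
\end{equation}
Hence
\[
 \Lambda:=\sup_w\frac{\theta\,\HH^s_\infty(E'\cap D_w)}{\omega(D_w)}\le(2/\kappa)^s<\infty.
\]

Suppose that $\Lambda>1$, and fix a word $w$. By Lemma \ref{lem:theta} there is a compact set $U\subset D_w$ with $\omega(U)=\theta\max\{\diam U,\kappa\rho_w\}^s$. In particular,
\[
 \theta(\diam U)^s\le\omega(U),\qquad\omega(U)\ge(\kappa/2)^s\omega(D_w).
\]
The maximal copies $D_v\subset D_w\setminus U$ are pairwise disjoint. They cover $(E'\cap D_w)\setminus U$, because $U$ is closed. Therefore
\[
 \theta\,\HH^s_\infty(E'\cap D_w)\le\omega(U)+\Lambda\big(\omega(D_w)-\omega(U)\big)\le\big(\Lambda-(\Lambda-1)(\kappa/2)^s\big)\,\omega(D_w).
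\]
Taking the supremum over $w$ gives a contradiction. So $\Lambda\le1$.

On sets of diameter at most $t$, the premeasures $\HH^s_t$ and $\HH^s_\infty$ agree. With $t=2R^{-N}$ we obtain
\[
 \theta\,\HH^s_t(E')\le\sum_{|w|=N}\theta\,\HH^s_\infty(E'\cap D_w)\le\sum_{|w|=N}\omega(D_w)\le1.
\]
Letting $N\to\infty$ gives $\theta\HH^s(E)\le1$, as required.

In cases (A) and (B) the alphabet is finite, so $E=E'$ is a Cantor set. Given $x\in E$ and $0<t\le2$, let $w$ be the shortest word with $x\in D_w$ and $2\rho_w<t$. Then $D_w\subset B(x,t)$ and $2\rho_w\ge t\min_zr_z^-$. By \eqref{eq:cylinder}, $\omega(B(x,t))$ is at least a constant times $t^s$. The upper bound is contained in \eqref{eq:limit}. Thus $E$ is $s$-Ahlfors regular.
\end{proof}

\section{Sharpness of the ranges}\label{sec:sharp}

In this section $s>n-2$ is arbitrary, and constants may depend on the sets and functions involved. Let $K$ be a nonpolar compact set. Suppose that $G_K(x)=0$ and that $\omega_K(B(x,t))\le Mt^s$ for all $t>0$. By \eqref{eq:jensen}, the mean of $G_K$ on $\partial B(x,t)$ is at most $Mt^\gamma/\gamma$. Since $G_K$ is nonnegative and subharmonic, averaging over $B(y,|y-x|)\subset B(x,2|y-x|)$ gives
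\begin{equation}\label{eq:growth}
 G_K(y)\le C(n,s)\,M\,|y-x|^\gamma\qquad\text{for all }y\in\R^n.
\end{equation}
The next lemma limits the exponents for which such a bound can hold along a whole boundary.

\begin{lemma}[Touching points]\label{lem:touch}
Let $F\subset\R^n$ be closed and nonempty, and let $\gamma>0$. Let $u$ be harmonic and not identically zero in $\R^n\setminus F$, with $0\le u\le C\dist(\cdot,F)^\gamma$. Then $\gamma\le1$. If $F=\Pi$, then $\gamma=1$. If $F\subsetneq\Pi$, then $\gamma\le1/2$.
\end{lemma}

\begin{proof}
Take $a\notin F$ with $u(a)>0$. The function $u$ is positive in $B(a,\dist(a,F))$ and tends to $0$ at a point where this ball touches $F$. Hopf's lemma gives $\gamma\le1$.

If $F=\Pi$, then in each half-space $u$ is a nonnegative harmonic function with zero boundary values, hence a multiple of $|x_n|$. One of the two multiples is nonzero, and this forces $\gamma=1$.

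If $F\subsetneq\Pi$, then $\R^n\setminus F$ is connected and $u>0$ there. After a translation along $\Pi$ and a dilation, we may assume that $F\subset S:=\Pi\setminus B(0,1)$ and that $F$ contains a unit vector $e$. Let $g$ be the Green function of the flat disk from \eqref{eq:disk}, and consider its Kelvin transform
\[
 v(x)=|x|^{2-n}g(x/|x|^2).
\]
This function is harmonic outside $S\cup\{0\}$ and tends to $0$ on $S$ and at infinity. We have $u\ge cv$ on $\partial B(0,1/2)$ for some $c>0$. By the maximum principle, the same holds in $\{|x|>1/2\}\setminus S$. For small $t>0$, \eqref{eq:g-flat} then gives
\[
 c\,t^{1/2}\le u((1-t)e)\le Ct^\gamma.
\]
Hence $\gamma\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Write $\omega=\omega_K$ and $\theta^*(x)=\limsup_{t\to0}t^{-s}\omega(B(x,t))$. Suppose that $0<\theta^*<\infty$ on a set of positive $\omega$-measure. Since $G_K=0$ $\omega$-a.e., there are $M<\infty$ and a compact set $A\subset K$ with $\omega(A)>0$ such that every $x\in A$ satisfies
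\[
 G_K(x)=0,\qquad\theta^*(x)>0,\qquad\omega(B(x,t))\le Mt^s\quad\text{for all }t>0.
\]
By \eqref{eq:growth}, $G_K\le C\dist(\cdot,A)^\gamma$. By the Lebesgue--Besicovitch density theorem, there is $x_0\in A$ with
\begin{equation}\label{eq:density-point}
 \omega(B(x_0,t)\setminus A)=o\big(\omega(B(x_0,t))\big)=o(t^s)\qquad\text{as }t\to0.
\end{equation}

Choose $t_i\to0$ with $\omega(B(x_0,t_i))\ge ct_i^s$, and set
\[
 u_i(y)=t_i^{-\gamma}G_K(x_0+t_iy),\qquad A_i=(A-x_0)/t_i.
\]
Then $0\in A_i$ and $0\le u_i\le C\dist(\cdot,A_i)^\gamma$. The Riesz measure of $u_i$ is $\mu_i(U)=t_i^{-s}\omega(x_0+t_iU)$. After passing to a subsequence, $u_i$ converges in $L^1_{\mathrm{loc}}$ to a subharmonic function $u$, and $\mu_i$ converges vaguely to its Riesz measure $\mu$. We may also assume that $\dist(\cdot,A_i)\to\dist(\cdot,A_\infty)$ locally uniformly, for a closed set $A_\infty\ni0$. Thus
\[
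 0\le u\le C\dist(\cdot,A_\infty)^\gamma\qquad\text{a.e. in }\R^n.
\]

A compact set disjoint from $A_\infty$ is disjoint from $A_i$ for large $i$, so its $\mu_i$-measure tends to $0$ by \eqref{eq:density-point}. Hence $u$ is harmonic outside $A_\infty$. Moreover $\mu(\overline B(0,1))\ge c$, so $u$ does not vanish a.e. Since $u=0$ a.e. on $A_\infty$, it is not identically zero outside $A_\infty$. Finally, if $K\subset\Pi$, then $A_\infty\subset\Pi$. Lemma \ref{lem:touch} now contradicts our assumption, which is that $\gamma>1$, or that $K\subset\Pi$ and $1/2<\gamma<1$. This proves the first assertion.

Now let $\HH^s(F)<\infty$. The standard density estimates \cite[Theorem 6.9]{Mat95} give $\HH^s(\{\theta^*=\infty\})=0$ and $\omega(F\cap\{\theta^*=0\})=0$. So $\omega$ is concentrated on $(\R^n\setminus F)\cup\{\theta^*=\infty\}$, which is a null set for $\HH^s|_F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
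Theorem \ref{thm:existence} provides all the examples except the one for $s=n-1$ in (ii). For that exponent, take a sphere with $\HH^{n-1}$ measure equal to $1$.

Conversely, suppose that a nonpolar compact set $K$ satisfies \eqref{eq:equal}. Then $\HH^s(K)=1$, and so $s>n-2$. Theorem \ref{thm:singular}, applied with $F=K$, excludes $s>n-1$. If $K\subset\Pi$, it also excludes $n-3/2<s<n-1$.

The only case left is $K\subset\Pi$ and $s=n-1$. Here \eqref{eq:equal} gives $\omega_K(B(x,t))\le Ct^{n-1}$ for all $x$ and $t$. The zeros of $G_K$ are dense in $\supp\omega_K$, so \eqref{eq:growth} gives $G_K\le C\dist(\cdot,\supp\omega_K)$. This contradicts Lemma \ref{lem:touch}, because $\supp\omega_K$ is a proper closed subset of $\Pi$.
\end{proof}

\end{document}
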